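\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dint}{{\rm d}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Adv}{\operatorname{Adv}}

\title{Edgeworth expansions and the low-degree conjecture for algebraic decision trees}
\author{Claude}
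\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The low-degree conjecture predicts that a distribution whose moments of degree at most $D$ are close to the Gaussian ones becomes hard to distinguish from the Gaussian once a little noise is added. We prove this prediction for algebraic decision trees. For every fixed degree and noise level, in any dimension and without any symmetry assumption, it holds for all trees of depth $o(\sqrt D)$. It fails at depth of order $D$, and without noise it fails at depth of order $\log D$. We also prove it in total variation for the joint law of algebraically independent polynomial statistics. Both results come from an Edgeworth expansion with an exponentially small remainder. The proof combines the integration-by-parts scheme used by Mansanarez \cite{Man} on sums of Wiener chaoses with a dimension-free division theorem for polynomial maps.
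\end{abstract}

\section{Introduction}

An Edgeworth expansion replaces a probability law by an explicit signed measure with the same first moments. In high-dimensional statistics, such a signed measure appears under another name: its density is the \emph{low-degree likelihood ratio}. The size of this density is widely used to predict which testing problems are computationally hard, but the prediction has been proved for very few classes of algorithms.

\medskip

We start from the work of Mansanarez \cite{Man}, which extends that of Mansanarez, Poly and Swan \cite{MPS}. There, the law of an element of a finite sum of Wiener chaoses is approximated in total variation by a moment-matching signed measure. The method is to apply a polynomial of the form $\xi(\xi+1)\cdots(\xi+k-1)$ to the Ornstein--Uhlenbeck generator and to integrate by parts. The remainder becomes the integral of an undifferentiated test function against a weight which lies in a finite sum of chaoses, and hypercontractivity controls this weight.

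\medskip

We use this scheme for a different purpose. A weight in a finite sum of chaoses is a polynomial, so it can be estimated under \emph{any} law whose low-degree moments are controlled. Let $\gamma$ be the standard Gaussian measure on $\R^n$ and $(H_\alpha)$ the orthonormal Hermite polynomials. Let $X$ have a law $\mu$ with finite moments of order $D$, and set
\begin{align*}
\ell:=\sum_{|\alpha|\le D}\E[H_\alpha(X)]\,H_\alpha,\qquad \Lambda:=\|\ell\|_{L^2(\gamma)},\qquad \Adv:=\|\ell-1\|_{L^2(\gamma)}=\sqrt{\Lambda^2-1}.
\end{align*}
For $t\in[0,1)$, let $\mu_t$ be the law of $tX+\sqrt{1-t^2}\,Y$, with $Y\sim\gamma$ independent of $X$. The signed measure
\begin{align*}
\bg_{\mu,t,D}:=\Big(\sum_{|\alpha|\le D}t^{|\alpha|}\,\E[H_\alpha(X)]\,H_\alpha\Big)\,\gamma
\end{align*}
has the same moments as $\mu_t$ up to degree $D$. The question is which algorithms cannot tell $\mu_t$ from $\bg_{\mu,t,D}$.

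\medskip

Two difficulties arise. The polynomials that an algorithm evaluates need not be close to Gaussian, so the small parameter of \cite{Man} is not available. Moreover, a direct integration by parts produces weights whose size grows with $n$, and the usual Malliavin weights are singular at critical points. Most of the paper is devoted to constructing weights with neither defect.

\subsection{The low-degree conjecture}

Hopkins \cite{Hop} conjectured that if $\mu$ is sufficiently symmetric and $\Adv$ is bounded for $D$ slightly larger than $\log n$, then for fixed $t<1$ no efficient test distinguishes $\mu_t$ from the null law with vanishing error; see also \cite{KWB}. Holmgren and Wein \cite{HW} showed that noise and symmetry cannot simply be dropped. Buhai, Hsieh, Jain and Kothari \cite{BHJK} disproved the quasi-polynomial version of the conjecture. It is therefore important to know which classes of algorithms a bound on $\Adv$ does exclude.

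This question was put forward by Hsieh, Kane, Kothari, Li, Mohanty and Tiegel \cite{HKKLMT}, whose work is the closest to ours. Under a Gaussian null law, they obtain indistinguishability in total variation for two particular kinds of statistics. These are symmetric polynomials of degree $O(\log n/\log\log n)$ of a vector, and a subgraph count of constant size of a matrix. Their results leave open general polynomial statistics, and algorithms which choose their statistics adaptively.

The sign of a single polynomial has been studied separately. Kane \cite{Kan11} showed that it is fooled by bounded independence, and lower bounds against such tests in non-Gaussian component analysis are given in \cite{DKLP,Wan}. In work on pseudorandom generators, Kane \cite{Kan14} proved that, as $t\to0$, matching $O_{d,k}(1)$ moments gives an error $O_{d,k}(t^k)$ in degree $d$. In degree two he obtained an exponentially small error, for small $t$ and under a stronger assumption on $\mu$ \cite{Kan15}. Yao and Zhao \cite{YZ} treat functions of several signs, with polynomially small error, when $\mu$ is a sum of many independent moment-matching vectors. A decision tree of depth $T$ may have $2^T$ leaves, so a union bound with polynomially small errors only reaches logarithmic depth.

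\subsection{Main result}

An \emph{algebraic decision tree} of degree $d$ and depth $T$ \cite{SY} is an algorithm which, on input $x\in\R^n$, asks for at most $T$ signs of real polynomials of degree at most $d$ at $x$. Each polynomial may depend arbitrarily on the previous answers. The leaves of the tree form a partition of $\R^n$. Throughout, $d,T,m\ge1$, $\eps\in(0,\frac12]$, and
\begin{align}\label{eq:K}
K(d,t):=\begin{cases}Cd^3&\text{if } t\le \frac1{1000d},\\[2pt] \big(\frac{2}{1-t}\big)^{2^{Cd}}&\text{otherwise,}\end{cases}
\end{align}
where $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:trees}
Let $t\in[0,1)$ and $D\ge K(d,t)\,(T+\log(1/\eps))^2$. For every $n$, every $\mu$ and every algebraic decision tree of degree $d$ and depth $T$,
\begin{align}\label{eq:trees}
\sum_{\text{leaves }S}\big|\mu_t(S)-\bg_{\mu,t,D}(S)\big|\le \eps\Lambda .
\end{align}
In particular, every union $S$ of leaves satisfies
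\begin{align}\label{eq:test}
|\mu_t(S)-\gamma(S)|\le \Adv\,\sqrt{\gamma(S)(1-\gamma(S))}+\eps\Lambda .
\end{align}
\end{theorem}

Taking $\log(1/\eps)=D^{1/3}$ gives the conjecture for this model of computation, in both of its usual forms.

\begin{corollary}\label{cor:trees}
Fix $d$ and $t<1$. Consider a sequence of testing problems with $D\to\infty$, and the acceptance regions $S$ of trees of degree $d$ and depth $o(\sqrt D)$. If $\Adv\to0$, then $\mu_t(S)-\gamma(S)\to0$. If $\Adv$ is bounded and $\gamma(S)\to0$, then $\mu_t(S)\to0$.
\end{corollary}

Trees can read polynomial statistics to any finite precision. Our second result lets the test see their exact values. Let $p=(p_1,\dots,p_m)$ be polynomials of variance one under $\gamma$, and put
\begin{align*}
\Gamma:=(\nabla p_i\cdot\nabla p_j)_{i,j\le m},\qquad \kappa:=\min\Big(1,\int\det\Gamma\,\dint\gamma\Big),\qquad m_\eps:=m+\log(1/\eps).
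\end{align*}
By the Jacobian criterion, $\kappa>0$ exactly when the $p_i$ are algebraically independent.

\begin{theorem}\label{thm:stats}
Let $t\in[0,1)$, let the $p_i$ have degree at most $d$, and suppose that $\kappa>0$ and
\begin{align*}
D\ge K(d,t)\,m_\eps\big(m_\eps^2+\log(1/\kappa)\big).
\end{align*}
Then \eqref{eq:test} holds for $S=p^{-1}(B)$, for every Borel set $B\subset\R^m$. Hence the laws of $p$ under $\mu_t$ and $\gamma$ are at total variation distance at most $\frac12\Adv+\eps\Lambda$.
\end{theorem}

\begin{remark}
When $m=1$, the Poincar\'e inequality gives $\kappa=1$, so Theorem \ref{thm:stats} applies to every nonconstant polynomial of degree at most $d$. Suppose next that the $p_i$ are obtained by normalizing algebraically independent polynomials with integer coefficients of size $n^{O(1)}$, such as subgraph counts. Before normalization, some Jacobian minor is a nonzero integer polynomial, so its $L^2$ norm is at least one. For fixed $d$ this gives $\log(1/\kappa)=O(m\log n)$. Thus any fixed number of such statistics is covered as soon as $D/\log n\to\infty$.
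\end{remark}

\begin{remark}
We do not prove the conjecture for all efficient algorithms, nor for a null law on the discrete cube. For $t$ close to one, our constant is doubly exponential in $d$. In that range we therefore do not recover the result of \cite{H​KKLMT} on symmetric polynomials of growing degree. Finally, the optimal depth in Corollary \ref{cor:trees} lies between $\sqrt D$ and $D$ (Example \ref{ex:code}), and we do not determine it.
\end{remark}

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects notations and facts from Gaussian analysis. In Section \ref{sec:overview}, we state the Edgeworth expansion and deduce Theorem \ref{thm:trees} from it. Section \ref{sec:strong} proves the expansion when $t\le1/(1000d)$, and contains the division theorem. Section \ref{sec:weak} treats every $t<1$. In Section \ref{sec:refine}, we prove Theorem \ref{thm:stats} and give examples and counterexamples.

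\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

\begin{itemize}
\item $Y$ and $W$ are standard Gaussian vectors in $\R^n$, and $X,Y,W$ are independent.
\item For $t\in[0,1]$, we write $\bar t:=\sqrt{1-t^2}$.
\item $|\cdot|$ is the Euclidean (Hilbert--Schmidt) norm of a vector, matrix or tensor. For a multi-index, $|\alpha|$ is the sum of its entries.
\item $\|\cdot\|_a$ and $\langle\cdot,\cdot\rangle$ are the $L^a$ norm and the $L^2$ inner product for the \emph{standard Gaussian} measure, on $\R^n$ or on $\R^{2n}$. Functions may take values in a Euclidean space.
\item $\PP_i$ is the space of polynomials of degree at most $i$ on $\R^n$. Its dimension is $\binom{n+i}{n}$.
\item $C$ denotes absolute constants, whose value may change.
\end{itemize}

\subsection{Analysis on the Gaussian space}

We refer to \cite{Jan} for the standard facts of this section. Let $J_i$ be the orthogonal projection onto the $i$-th Wiener chaos $\WW_i=\operatorname{span}\{H_\alpha:|\alpha|=i\}$. The Ornstein--Uhlenbeck generator is $\mathrm L=-\sum_i iJ_i$. We parametrize its semigroup by the correlation:
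\begin{align*}
U_th(x):=\sum_{i\ge0}t^iJ_ih(x)=\E[h(tx+\bar tY)].
\end{align*}
Thus $\int h\,\dint\mu_t=\E[U_th(X)]$ and $\int h\,\dint\bg_{\mu,t,D}=\langle U_th,\ell\rangle$. Nelson's hypercontractive inequality states that
\begin{align}\label{eq:hyper}
\|F\|_a^2\le\sum_{i\ge0}(a-1)^i\|J_iF\|_2^2,\qquad a\ge2 .
\end{align}
It holds for vector-valued $F$ because $|U_tF|\le U_t|F|$. The Carbery--Wright inequality \cite{CW} provides an absolute constant $C_0\ge1$ such that, for every nonzero $Q\in\PP_d$ and every $\eta>0$,
\begin{align}\label{eq:CW}
\gamma\big(|Q|\le\eta\|Q\|_2\big)\le C_0\,d\,\eta^{1/d}.
\end{align}

The adjoint of $\partial_l$ is $\partial_l^*=x_l-\partial_l$. For $\Psi$ with values in $(\R^n)^{\otimes j}$, we put
\begin{align*}
\delta^j\Psi:=\sum_{l_1,\dots,l_j}\partial^*_{l_1}\cdots\partial^*_{l_j}\Psi_{l_1\dots l_j},\qquad \bH_j:=(\partial^*_{l_1}\cdots\partial^*_{l_j}1)_{l_1,\dots,l_j}.
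\end{align*}
For $F\in\WW_i$, one has $\|\nabla^jF\|_2^2=i(i-1)\cdots(i-j+1)\|F\|_2^2$. By duality, if the entries of $\Psi$ lie in $\WW_i$, then
\begin{align}\label{eq:div}
\delta^j\Psi\in\WW_{i+j}\qquad\text{and}\qquad\|\delta^j\Psi\|_2^2\le\frac{(i+j)!}{i!}\,\|\Psi\|_2^2 .
\end{align}
The same holds on $\R^{2n}$ for the operator $\delta_y^j$ which acts on the second variable only. In particular, $\|e\cdot\bH_j\|_2^2\le j!\,|e|^2$ for every constant tensor $e$.

By definition of $\ell$, we have $\E[Q(X)]=\langle Q,\ell\rangle$ for $Q\in\PP_D$. This is the only information on $\mu$ that we use, often in the following form.

\begin{lemma}\label{lem:transfer}
If $Q$ is a polynomial map on $\R^{2n}$ of degree at most $D/2$, then
\begin{align*}
\E\big[|Q(X,Y)|^2\big]\le\Lambda\|Q\|_4^2\qquad\text{and}\qquad\E\,|Q(X,Y)|\le\Lambda\|Q\|_4 .
\end{align*}
\end{lemma}
\begin{proof}
The function $x\mapsto\E[|Q(x,Y)|^2]$ lies in $\PP_D$, and its $L^2$ norm is at most $\|Q\|_4^2$. This gives the first bound. The second follows because $\Lambda\ge1$.
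\end{proof}

\begin{lemma}\label{lem:faa}
Let $p_1,\dots,p_m\in\PP_d$ have variance at most one, and let $j\ge1$. There are polynomial maps $s_\beta:\R^n\to(\R^n)^{\otimes j}$ of degree at most $jd$, indexed by the $\beta\in\mathbb N^m$ with $1\le|\beta|\le j$, such that for every smooth $f:\R^m\to\R$,
\begin{align*}
\nabla^j(f\circ p)=\sum_\beta(\partial^\beta f)(p)\,s_\beta,\qquad\text{and}\qquad\sum_\beta\|s_\beta\|_8\le\big(m(8j)^{2d}\big)^j .
\end{align*}
The number of indices $\beta$ is at most $2^{m+j}$.
\end{lemma}
\begin{proof}
Fa\`a di Bruno's formula has one term for each partition of $\{1,\dots,j\}$ with blocks labelled by $\{1,\dots,m\}$. There are at most $(jm)^j$ terms. Up to a permutation of indices, each is a derivative of $f$ times a tensor product of at most $j$ factors $\nabla^ap_l$, whose orders $a\ge1$ add up to $j$. By \eqref{eq:hyper}, $\|\nabla^ap_l\|_{8j}\le(8j)^{d/2}d^{a/2}$. H\"older's inequality bounds the $L^8$ norm of the product by $(8j)^{jd/2}d^{j/2}$. We conclude with $jd^{1/2}\le(8j)^{3d/2}$ and $\binom{m+j}{j}\le2^{m+j}$.
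\end{proof}

\subsection{Mehler spaces}

For $\theta\in(0,1)$, let $\HH_\theta$ be the Hilbert space of functions such that
\begin{align*}
\|a\|_{[\theta]}^2:=\sum_{i\ge0}\theta^{-i}\|J_ia\|_2^2<\infty .
\end{align*}
Their Hermite series converge locally uniformly. The reproducing kernel of $\HH_\theta$ is Mehler's kernel
\begin{align}\label{eq:mehler}
M_\theta(y,y')=\sum_\alpha\theta^{|\alpha|}H_\alpha(y)H_\alpha(y')=(1-\theta^2)^{-n/2}\exp\Big(\frac{\theta}{1-\theta^2}\Big[y\cdot y'-\frac\theta2\big(|y|^2+|y'|^2\big)\Big]\Big).
\end{align}
Given $q,\theta\in(0,1)$, we set
\begin{align}\label{eq:lambda}
\lambda=\lambda(q,\theta):=\frac{\theta(1-q)^2}{(q+\theta)(1+q\theta)}\in(0,1),\qquad F^w(u):=F\big(\sqrt{1-\lambda}\,w+\sqrt\lambda\,u\big).
\end{align}
The next lemma realizes all these localizations inside one Hilbert space. Put
\begin{align*}
r:=\frac{q+\theta}{1+q\theta},\qquad\varrho:=\sqrt{qr},\qquad\varsigma^2:=\frac{1+q}{1-q},
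\end{align*}
and, for $w\in\R^n$,
\begin{align*}
g_w:=\frac{M_\varrho(\cdot,\varsigma w)}{\sqrt{M_q(\varsigma w,\varsigma w)}},\qquad\psi_w(u):=\varsigma\big(\sqrt{1-\lambda}\,w+\sqrt\lambda\,u\big).
\end{align*}

\begin{lemma}\label{lem:window}
\begin{enumerate}
\item[(i)] In the orthonormal basis $b_\alpha:=r^{|\alpha|/2}H_\alpha$ of $\HH_r$, the coordinates $c_\alpha(w)$ of $g_w$ satisfy $\E[c_\alpha(W)c_{\alpha'}(W)]=(1-q)^nq^{|\alpha|}\mathbf 1_{\alpha=\alpha'}$.
\item[(ii)] For every $w$, the map $a\mapsto(a/g_w)\circ\psi_w$ is an isometry from $\HH_r$ onto $\HH_\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:mehler}, $c_\alpha(w)=q^{|\alpha|/2}H_\alpha(\varsigma w)\,M_q(\varsigma w,\varsigma w)^{-1/2}$. In particular $\|g_w\|_{[r]}=1$. Since $M_q(y,y)$ is proportional to $e^{q|y|^2/(1+q)}$, the law of $\varsigma W$ is $(1-q)^nM_q(y,y)\,\gamma(\dint y)$. Orthonormality of the $H_\alpha$ gives (i).

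For (ii), put $\chi:=r/(1-r^2)$ and $c:=\varrho(1+r)/(r(1+q))$. Using $\theta=(r-q)/(1-qr)$, one checks that
\begin{align*}
\frac{r^2}{1-r^2}-\frac{\varrho^2}{1-\varrho^2}=\chi\theta,\qquad\frac{\varrho}{1-\varrho^2}=\chi(1-\theta)c,\qquad c^2=1-\lambda,\qquad\chi\lambda\varsigma^2=\frac{\theta}{1-\theta^2}.
\end{align*}
Let $y_0:=c\varsigma w$. By the first two identities, up to an additive constant depending on $w$,
\begin{align*}
\log\frac{M_r(y,y')}{g_w(y)g_w(y')}=\chi\Big[(y-y_0)\cdot(y'-y_0)-\frac\theta2\big(|y-y_0|^2+|y'-y_0|^2\big)\Big].
\end{align*}
By the last two, substituting $y=\psi_w(u)$ and $y'=\psi_w(u')$ turns this into $\log M_\theta(u,u')$, again up to a constant. A Hilbert space of functions is determined by its reproducing kernel \cite{Aro}. Hence the map in (ii) is a bijection onto $\HH_\theta$ which multiplies all norms by the same factor. It sends the unit vector $g_w$ to the unit vector $1$, so this factor is one.
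\end{proof}

\subsection{Mollification}

Let $\varphi$ be the density of $\sum_{i\ge1}V_i/(2i^2)$, where the $V_i$ are independent and uniform on $[-1,1]$. It is supported in $[-1,1]$. The derivative of the density of the $i$-th summand is a measure of total mass $2i^2$, so $\varphi$ is smooth and $\int|\varphi^{(j)}|\le(2j^2)^j$. For a Borel function $f:\R^m\to[0,1]$ and $\eta>0$, put $f_\eta(c):=\int f(c+\eta v)\prod_i\varphi(v_i)\,\dint v$. Then $0\le f_\eta\le1$ and
\begin{align}\label{eq:moll}
\|\partial^\beta f_\eta\|_\infty\le(2k^2/\eta)^{|\beta|},\qquad 1\le|\beta|\le k .
\end{align}

\section{Overview of proof}\label{sec:overview}

Both theorems follow from an Edgeworth expansion in total variation for polynomial statistics blurred at a scale $\eta$. It involves $\eps$ and $\eta$ only through their logarithms. Define $K_0(d,t)$ as in \eqref{eq:K}, with $Cd$ in place of $Cd^3$. The constant in $K$ will be larger than the one in $K_0$.

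\begin{proposition}\label{prop:EE}
Let $t\in[0,1)$ and $\eta\in(0,\frac12]$, and let $p_1,\dots,p_m\in\PP_d$ have variance at most one. If $D\ge K_0(d,t)\,m_\eps\log(m_\eps/\eta)$, then for every Borel function $f:\R^m\to[0,1]$,
\begin{align}\label{eq:EE}
\Big|\int f_\eta(p)\,\dint\mu_t-\int f_\eta(p)\,\dint\bg_{\mu,t,D}\Big|\le\eps\Lambda .
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:trees}]
Write $\bg:=\bg_{\mu,t,D}$. We may delete from the tree the queries of constant polynomials. The zero set of a nonconstant polynomial is negligible for $\mu_t$ and $\bg$, which are absolutely continuous. Hence at most $2^T$ leaves matter. Each has the form $S=\{p_1>0,\dots,p_m>0\}$, with $m\le T$ and $\Var(p_i)=1$. If $m=0$, both measures give mass one to $S$, so we assume $m\ge1$.

Put $\eps':=2^{-T-1}\eps$ and $2\eta:=(\eps'^2/(C_0Td))^d$. Let $f^\pm$ be the indicator of $\{c\in\R^m:\min_ic_i>\mp\eta\}$. Then $f^-_\eta(p)\le\mathbf 1_S\le f^+_\eta(p)$, with equalities outside $\{\min_i|p_i|\le2\eta\}$. Since $\|p_i\|_2\ge1$, inequality \eqref{eq:CW} gives $\|f_\eta^\pm(p)-\mathbf 1_S\|_2\le\eps'$. Moreover,
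\begin{align*}
m_{\eps'}\log(m_{\eps'}/\eta)\le Cd^2\big(T+\log(1/\eps)\big)^2,
\end{align*}
so Proposition \ref{prop:EE} applies with $\eps'$. As the density $U_t\ell$ of $\bg$ has $L^2$ norm at most $\Lambda$,
\begin{align*}
\mu_t(S)\le\int f^+_\eta(p)\,\dint\mu_t\le\int f^+_\eta(p)\,\dint\bg+\eps'\Lambda\le\bg(S)+2\eps'\Lambda .
\end{align*}
Using $f^-$ gives the matching lower bound, and summing over the leaves proves \eqref{eq:trees}. Finally, every Borel function $h:\R^n\to[0,1]$ with Gaussian mean $a$ satisfies
\begin{align}\label{eq:CS}
\Big|\int h\,\dint\bg-a\Big|=\big|\langle h-a,U_t\ell-1\rangle\big|\le\Adv\,\sqrt{a(1-a)}.
\end{align}
This yields \eqref{eq:test}.
\end{proof}

We now describe the proof of Proposition \ref{prop:EE}. Put $h:=f_\eta\circ p$. We expand $\E[U_vh(X)]$ in powers of $v$, and its first Taylor coefficients are those of $\langle U_vh,\ell\rangle$. The remainder is governed by
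\begin{align*}
v^k\partial_v^kU_vh=(-1)^k\,\mathrm L(\mathrm L+1)\cdots(\mathrm L+k-1)\,U_vh ,
\end{align*}
where we recognize the annihilating polynomial of \cite{Man,MPS}. Following their strategy, we want to write $\partial_v^kU_vh(x)$ as $\E[h(vx+\bar vY)\,Q(x,Y)]$ with a polynomial weight $Q$.

Integrating by parts in all directions gives a weight of size about $n^{k/2}$. But by Lemma \ref{lem:faa}, the tensor $\nabla^kh$ lies at each point in the span of a few polynomial tensors $s_\beta$. We may therefore replace it by $A\nabla^kh$, for any matrix field $A$ with $As_\beta=s_\beta$. The orthogonal projection onto this span has a small Hilbert--Schmidt norm, but it is singular where the rank drops. The new ingredient is that there is an \emph{entire} field $A$, close to a polynomial, whose size does not depend on $n$.

This suffices when $t\le1/(1000d)$. For larger $t$, the same estimate shows that the error behaves like an analytic function of $v$ which vanishes to high order at zero, and we propagate its smallness up to $v=t$.

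\section{Proof of Proposition \ref{prop:EE} in the case $t\le1/(1000d)$}\label{sec:strong}

\subsection{A dimension-free division theorem}

We keep the notations of \eqref{eq:lambda} and Lemma \ref{lem:window}. The proof below bounds the trace of a projection by a Hilbert function. This device is familiar from Arveson's work on the curvature of Hilbert modules \cite{Arv}. Averaging over a Gaussian base point is what removes the dimension. Localization at such a point is standard in the study of threshold functions \cite{Kan14,KM}.

\begin{proposition}\label{prop:division}
Let $\EE$ be a Euclidean space, let $s_1,\dots,s_M:\R^n\to\EE$ be polynomial maps of degree at most $b$, and let $q,\theta\in(0,1)$. There is a continuous map $(w,u)\mapsto A_w(u)\in\operatorname{End}(\EE)$ such that $A_w(u)s_i^w(u)=s_i^w(u)$ for all $w,u,i$, and
\begin{align*}
\E\big[\|A_W\|_{[\theta]}^2\big]\le Mq^{-b}.
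\end{align*}
\end{proposition}
\begin{proof}
\underline{Step 1}: the field $A_w$. Consider the closed subspace
\begin{align*}
\mathcal S:=\big\{a\in\HH_r\otimes\EE:\ a(y)\cdot s_i(y/\varsigma)=0\text{ for all }y\text{ and }i\big\},
\end{align*}
and let $\Pi$ be the orthogonal projection onto $\mathcal S^\perp$. Fix an orthonormal basis $(e_l)$ of $\EE$ and put $a_{w,l}:=\Pi(g_we_l)$. Let $A_w(u)$ be the matrix whose $l$-th row is $(a_{w,l}/g_w)(\psi_w(u))$. It is continuous in $(w,u)$, because $w\mapsto g_w$ is continuous in $\HH_r$. Since $g_we_l-a_{w,l}\in\mathcal S$, we have
\begin{align*}
\frac{a_{w,l}(y)}{g_w(y)}\cdot s_i(y/\varsigma)=e_l\cdot s_i(y/\varsigma).
\end{align*}
Taking $y=\psi_w(u)$ gives $A_ws_i^w=s_i^w$. By the two parts of Lemma \ref{lem:window},
\begin{align}\label{eq:trace}
\E\big[\|A_W\|_{[\theta]}^2\big]=\sum_l\E\big[\|\Pi(g_We_l)\|_{[r]}^2\big]=(1-q)^n\sum_{\alpha,l}q^{|\alpha|}\,\|\Pi(b_\alpha e_l)\|_{[r]}^2 .
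\end{align}

\noindent\underline{Step 2}: counting dimensions. The quantity
\begin{align*}
\tau_j:=\sum_{|\alpha|\le j}\sum_l\|\Pi(b_\alpha e_l)\|_{[r]}^2
\end{align*}
is the squared Hilbert--Schmidt norm of the restriction of $\Pi$ to $\PP_j\otimes\EE$. This restriction is a contraction, so $\tau_j$ is at most its rank. Its kernel is $\mathcal S\cap(\PP_j\otimes\EE)$, which is also the kernel of the linear map
\begin{align*}
\PP_j\otimes\EE\longrightarrow(\PP_{j+b})^M,\qquad a\longmapsto\big(a\cdot s_i(\cdot/\varsigma)\big)_{i\le M}.
\end{align*}
Hence $\tau_j\le M\binom{n+j+b}{n}$. Since $q^{|\alpha|}=(1-q)\sum_{j\ge|\alpha|}q^j$, the right-hand side of \eqref{eq:trace} equals
\begin{align*}
(1-q)^{n+1}\sum_{j\ge0}q^j\tau_j\le Mq^{-b}\,(1-q)^{n+1}\sum_{i\ge0}q^i\binom{n+i}{n}=Mq^{-b}.\qquad\qedhere
\end{align*}
\end{proof}

\subsection{Integration by parts}

In this subsection, $h:\R^n\to[0,1]$ is smooth, with derivatives of polynomial growth. For $v\in[0,1)$, we use the orthogonal change of variables
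\begin{align*}
z:=vx+\bar vy,\qquad z':=\bar vx-vy ,
\end{align*}
and $\E_y$ denotes integration in $y$ against $\gamma$, with $x$ fixed.

\begin{lemma}\label{lem:derivative}
For $j\ge1$, one has $\partial_v^jU_vh(x)=\bar v^{-j}\,\E_y\big[\nabla^jh(z)\cdot\bH_j(z')\big]$. At $v=0$, this equals $j!\,J_jh(x)$.
\end{lemma}
\begin{proof}
We have $\partial^*_{z'_l}=\bar v\,\partial^*_{x_l}-v\,\partial^*_{y_l}$ and $\E_y\partial^*_{y_l}=0$. Therefore $\partial^*_{x_l}\E_y=\bar v^{-1}\E_y\partial^*_{z'_l}$. Since $\partial^*_{z'_l}$ commutes with multiplication by functions of $z$,
\begin{align*}
\delta^jU_v\nabla^jh(x)=\bar v^{-j}\,\E_y\big[\nabla^jh(z)\cdot\bH_j(z')\big].
\end{align*}
As $\partial_vz=z'/\bar v$, the case $j=1$ reads $\delta U_v\nabla h=\partial_vU_vh$. Applying this repeatedly to the derivatives of $h$ gives $\partial_v^jU_vh=\delta^jU_v\nabla^jh$. The value at zero follows from $U_v=\sum_iv^iJ_i$.
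\end{proof}

\begin{proposition}\label{prop:IPP}
Let $j\ge1$. Suppose that $\nabla^jh=\sum_\beta F_\beta s_\beta$, where the $F_\beta$ are finitely many bounded functions and the $s_\beta$ are polynomial maps of degree at most $jd$. Let $A$ be a matrix field such that $As_\beta=s_\beta$ almost everywhere for all $\beta$, and $\|A\|_{[1/32]}<\infty$. Let $N\ge0$ be an integer with $D\ge2N+4jd$. Then, for $v\in[0,1)$,
\begin{align*}
\E\,\big|\partial_v^jU_vh(X)\big|\le\Lambda\,j!\,\Big(\frac{6}{1-v^2}\Big)^j\|A\|_{[1/32]}\,\Big(1+2^{-N}\sum_\beta\|F_\beta\|_\infty\|s_\beta\|_8\Big).
\end{align*}
\end{proposition}
\begin{proof}
Put $B:=\sum_{i\le N}J_iA$ and $e_\beta:=s_\beta-Bs_\beta$. These are polynomial maps, and
\begin{align*}
\nabla^jh=B\nabla^jh+\sum_\beta F_\beta e_\beta
\end{align*}
at every point. We insert this identity in Lemma \ref{lem:derivative} and treat the two terms separately.

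\smallskip\noindent\underline{Step 1}: the main term. Since $(\nabla^jh)(z)=\bar v^{-j}\nabla_y^j[h(z)]$, integrating by parts in $y$ gives
\begin{align*}
\bar v^{-j}\,\E_y\big[B(z)\nabla^jh(z)\cdot\bH_j(z')\big]=\bar v^{-2j}\,\E_y\big[h(z)\,Q(x,y)\big],
\end{align*}
where
\begin{align*}
Q:=\sum_{i\le N}Q_i,\qquad Q_i:=\delta_y^j\big[(J_iA)(z)^\top\bH_j(z')\big].
\end{align*}
Under $\gamma\otimes\gamma$, the vectors $z$ and $z'$ are independent and standard. Hence the bracket lies in the chaos of order $i+j$ of $\R^{2n}$, and its squared norm is at most $j!\,\|J_iA\|_2^2$. By \eqref{eq:div}, $Q_i$ lies in the chaos of order $i+2j$ and
\begin{align*}
\|Q_i\|_2^2\le j!^2\binom{i+2j}{j}\|J_iA\|_2^2\le j!^2\,2^{i+2j}\|J_iA\|_2^2 .
\end{align*}
Then \eqref{eq:hyper} gives
\begin{align*}
\|Q\|_4^2\le j!^2\,36^j\sum_i6^i\|J_iA\|_2^2\le j!^2\,36^j\|A\|_{[1/32]}^2 .
\end{align*}
As $\deg Q\le N+2j\le D/2$ and $|h|\le1$, Lemma \ref{lem:transfer} bounds the contribution of this term by $\Lambda\,j!\,6^j\bar v^{-2j}\|A\|_{[1/32]}$.

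\smallskip\noindent\underline{Step 2}: the truncation error. Almost everywhere, $e_\beta=(A-B)s_\beta$. By \eqref{eq:hyper},
\begin{align*}
\|A-B\|_8^2\le\sum_{i>N}7^i\|J_iA\|_2^2\le4^{-N}\|A\|_{[1/32]}^2 .
\end{align*}
Hence $\|e_\beta\|_4\le2^{-N}\|A\|_{[1/32]}\|s_\beta\|_8$. The polynomial $e_\beta(z)\cdot\bH_j(z')$ has degree at most $N+2jd\le D/2$. Applying \eqref{eq:hyper} in the variable $z'$ bounds its $L^4$ norm by $3^{j/2}\sqrt{j!}\,\|e_\beta\|_4$. By Lemma \ref{lem:transfer}, the contribution of this term is at most
\begin{align*}
\Lambda\,\bar v^{-j}\,3^{j/2}\sqrt{j!}\;2^{-N}\|A\|_{[1/32]}\sum_\beta\|F_\beta\|_\infty\|s_\beta\|_8 .
\end{align*}
Adding the two contributions proves the claim.
\end{proof}

\subsection{Bounding the remainder}\label{ss:bounding}

From now on $h:=f_\eta\circ p$. Given an integer $k\ge m$, we choose
\begin{align*}
N:=\big\lceil k\log_2\big(2k^2\eta^{-1}m(8k)^{2d}\big)\big\rceil .
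\end{align*}
By Lemma \ref{lem:faa} and \eqref{eq:moll}, for every $1\le j\le k$ the tensors $s_\beta$ of order $j$ satisfy
\begin{align}\label{eq:N}
2^{-N}\sum_\beta\|\partial^\beta f_\eta\|_\infty\|s_\beta\|_8\le1 .
\end{align}
The condition $D\ge2N+4kd$ holds as soon as
\begin{align}\label{eq:D}
D\ge Cdk\log(2k/\eta).
\end{align}
Under this condition, all the derivatives $\partial_v^jU_vh$ with $j\le k$ are bounded by polynomials of degree at most $D$, locally uniformly in $v$, by Lemma \ref{lem:derivative}. We may thus differentiate under the expectation.

\begin{proof}[Proof of Proposition \ref{prop:EE} for $t\le1/(1000d)$]
Take $k:=m+\lceil\log_2(3/\eps)\rceil$, so that \eqref{eq:D} holds by assumption. Take $\theta:=1/64$ and $q:=d/(d+1)$. Then
\begin{align*}
\lambda\ge\frac{\theta}{(1+\theta)^2(d+1)^2}\ge\frac1{(17d)^2},
\end{align*}
and $\tau:=t/\sqrt\lambda\le1/50$. Consider
\begin{align*}
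\Phi(v):=\E\big[U_{v\sqrt\lambda}\,h(X)\big]=\E\big[U_vh^W(X)\big],\qquad0\le v\le\tau .
\end{align*}
The second equality holds because $\sqrt{1-\lambda}\,W+\sqrt\lambda\,\bar vY$ is a centered Gaussian vector with covariance $(1-\lambda v^2)I$.

Apply Proposition \ref{prop:division} to the tensors $s_\beta$ of order $k$. Here $M\le4^k$ and $b=kd$, so $\E[\|A_W\|_{[1/32]}^2]\le(4e)^k$. For each $w$,
\begin{align*}
\nabla^kh^w=\lambda^{k/2}\sum_\beta(\partial^\beta f_\eta)(p^w)\,s_\beta^w ,
\end{align*}
so Proposition \ref{prop:IPP} applies to $h^w$ and $A_w$. We average over $w=W$, using the Cauchy--Schwarz inequality, the bound $\E[\|s_\beta^W\|_8^2]\le\|s_\beta\|_8^2$ and \eqref{eq:N}. For $v\le\tau$, this gives
\begin{align*}
\frac{\tau^k}{k!}\,|\Phi^{(k)}(v)|\le2\Lambda\Big(\frac{12\sqrt e\,\tau}{1-\tau^2}\Big)^k\le2\Lambda\,2^{-k}.
\end{align*}
By Lemma \ref{lem:derivative}, the Taylor polynomial of $\Phi$ of degree $k-1$ at zero takes at $\tau$ the value $\sum_{j<k}t^j\langle J_jh,\ell\rangle$. This differs from $\langle U_th,\ell\rangle$ by at most $t^k\Lambda$. Since $\Phi(\tau)=\int h\,\dint\mu_t$, the left-hand side of \eqref{eq:EE} is at most $3\cdot2^{-k}\Lambda\le\eps\Lambda$.
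\end{proof}

\section{Expansion at an arbitrary noise level}\label{sec:weak}

\subsection{Removing the base point}

When $t$ is close to one, there is too little noise to localize. We use a single global field instead.

\begin{proposition}\label{prop:global}
There is an absolute constant $q_0\in(0,1)$ with the following property. For $s_1,\dots,s_M$ as in Proposition \ref{prop:division}, there is a matrix field $A$ such that $As_i=s_i$ almost everywhere for all $i$, and $\|A\|_{[1/32]}^2\le Mq_0^{-b}$.
\end{proposition}
\begin{proof}
Take $\theta:=1/64$. Since $\lambda(q,\theta)\to1$ as $q\to0$, we can fix $q_0$ such that $\lambda=\lambda(q_0,\theta)\ge62/63$. Then $\theta':=1-\lambda+\lambda\theta\le1/32$. Let $A_w$ be given by Proposition \ref{prop:division}, and define
\begin{align*}
Z:=\sqrt{1-\lambda}\,W+\sqrt\lambda\,Y,\qquad A(Z):=\E\big[A_W(Y)\,\big|\,Z\big].
\end{align*}
From $A_W(Y)s_i(Z)=s_i(Z)$, we get $As_i=s_i$ almost everywhere. For every polynomial matrix field $B$,
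\begin{align*}
\langle A,B\rangle=\E\big[\langle A_W,B^W\rangle\big]\le\big(Mq_0^{-b}\big)^{1/2}\,\E\big[\langle B^W,U_\theta B^W\rangle\big]^{1/2}.
\end{align*}
The last expectation equals $\E[B(Z)\cdot B(Z')]$, where $Z$ and $Z'$ are standard Gaussian vectors with correlation $\theta'$. It is thus $\sum_i\theta'^i\|J_iB\|_2^2$. Choosing $B=\sum_{i\le I}\theta'^{-i}J_iA$ and letting $I\to\infty$ gives $\|A\|_{[\theta']}^2\le Mq_0^{-b}$, which implies the claim.
\end{proof}

\subsection{Propagation of smallness}

The next lemma is a version, for finitely many derivatives, of the classical argument by a chain of discs for analytic functions.

\begin{lemma}\label{lem:propagation}
Let $L\ge1$, $k\ge1$ and $\phi\in\mathcal C^k([0,1))$. Suppose that $\phi^{(j)}(0)=0$ for $j<k$, and that
\begin{align*}
|\phi^{(j)}(v)|\le j!\,\Big(\frac{L}{1-v}\Big)^j,\qquad0\le j\le k,\quad v\in[0,1).
\end{align*}
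Then $|\phi(t)|\le9\cdot2^{-k(1-t)^{7L}}$ for every $t\in[0,1)$.
\end{lemma}
\begin{proof}
Put $R(v):=(1-v)/L$ and
\begin{align*}
a_j(v):=\frac{|\phi^{(j)}(v)|\,R(v)^j}{j!}\le1,\qquad E(v):=\max\Big(4^{-k},\ \max_{j\le k}4^{-j}a_j(v)\Big)\le1 .
\end{align*}
Then $E(0)=4^{-k}$. Let $v\le v'\le v+R(v)/16$. On $[v,v']$, the function $R$ lies between $\frac{15}{16}R(v)$ and $R(v)$. For $j<k$, Taylor's formula for $\phi^{(j)}$ gives
\begin{align*}
a_j(v')&\le\sum_{i=j}^{k-1}\binom ij16^{j-i}a_i(v)+\binom kj16^{j-k}\Big(\frac{16}{15}\Big)^k\\
&\le E(v)\,4^j\Big(\frac43\Big)^{j+1}+8^j\,5^{-k}\le3E(v)\,8^j ,
\end{align*}
where we used $\binom kj2^j\le3^k$. Since also $a_j(v')\le1$, we get $a_j(v')\le(3E(v))^{2/3}4^j$. Together with $4^{-k}\le E(v)\le(3E(v))^{2/3}$, this shows that
\begin{align*}
\frac{E(v')}9\le\Big(\frac{E(v)}9\Big)^{2/3}.
\end{align*}
A step of maximal length multiplies $1-v$ by $1-1/(16L)$. We therefore reach $t$ in $I\le1+16L\log\frac1{1-t}$ steps, and $(2/3)^I\ge\frac23(1-t)^{7L}$. Finally, $|\phi(t)|\le E(t)\le9\cdot4^{-k(2/3)^I}$.
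\end{proof}

\subsection{Estimation of the remainder}

\begin{proof}[Proof of Proposition \ref{prop:EE} for $t>1/(1000d)$]
Put
\begin{align*}
L:=9q_0^{-d/2},\qquad k:=\big\lceil(1-t)^{-7L}\big(m+\log_2(27/\eps)\big)\big\rceil .
\end{align*}
Since $L\le2^{Cd}$, the assumption on $D$ implies \eqref{eq:D}. We choose $N$ as in Section \ref{ss:bounding} and study
\begin{align*}
\phi(v):=\E[U_vh(X)]-\langle U_vh,\ell\rangle .
\end{align*}
By Lemma \ref{lem:derivative}, both terms have $j$-th derivative $j!\,\langle J_jh,\ell\rangle$ at zero, for $0\le j\le k$. Hence $\phi^{(j)}(0)=0$ for these $j$.

The second term is a polynomial in $v$, bounded by $\Lambda$ on the complex unit disc. By Cauchy's estimate, its $j$-th derivative is at most $\Lambda\,j!\,(1-v)^{-j}$ in absolute value. For the first term and $1\le j\le k$, apply Proposition \ref{prop:global} to the tensors $s_\beta$ of order $j$. It gives a field $A$ with $\|A\|_{[1/32]}\le2^{(m+j)/2}q_0^{-jd/2}$. Proposition \ref{prop:IPP} and \eqref{eq:N} then yield
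\begin{align*}
|\phi^{(j)}(v)|\le3\Lambda\,2^{m/2}\,j!\,\Big(\frac{L}{1-v}\Big)^j .
\end{align*}
This bound also holds for $j=0$. By Lemma \ref{lem:propagation},
\begin{align*}
|\phi(t)|\le27\,\Lambda\,2^{m/2}\,2^{-k(1-t)^{7L}}\le\eps\Lambda ,
\end{align*}
which is \eqref{eq:EE}.
\end{proof}

This completes the proof of Theorem \ref{thm:trees}.

\section{Refinements and limitations}\label{sec:refine}

\subsection{Statistics observed exactly}

To prove Theorem \ref{thm:stats}, we remove the mollification. The localized integration by parts in Step 2 below is classical; see \cite{NNP,BKZ}. We need explicit constants, and a small ball estimate under $\mu_t$.

\begin{lemma}\label{lem:smoothing}
Let $p_1,\dots,p_m\in\PP_d$ have variance one, with $\kappa>0$. Put $r:=md$ and let $t\in[0,1)$. There is $\eta\in(0,\frac12]$, independent of $\mu$, such that
\begin{align*}
\log(1/\eta)\le C\big(r^2\log(2/\bar t\,)+r\log(1/\eps)+\log(1/\kappa)\big)
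\end{align*}
and, whenever $D\ge8r$, every Borel function $f:\R^m\to[0,1]$ satisfies $\big|\int(f-f_\eta)(p)\,\dint\mu_t\big|\le4\eps\Lambda$.
\end{lemma}
\begin{proof}
Put $Z:=tX+\bar tY$ and $\Delta:=\det\Gamma$. By the Cauchy--Binet formula, $\Delta=|\omega|^2$, where $\omega$ is the vector of $m\times m$ minors of the Jacobian matrix of $p$. Its degree is at most $r$.

\smallskip\noindent\underline{Step 1}: $\Delta(Z)$ is rarely very small. Define $\Xi$ by $\Xi^2:=16\cdot3^r\,\bar t^{-2r}/\eps$. Choose $i\le r$ which maximizes $\Xi^i\|J_i\omega\|_2$, and set
\begin{align*}
\nu:=\|J_i\omega\|_2,\qquad\omega^+:=\sum_{l>i}J_l\omega .
\end{align*}
Then $\|J_l\omega\|_2\le\Xi^{i-l}\nu$ for all $l$. It follows that $\kappa\le(r+1)\Xi^{2r}\nu^2$ and $\|\omega^+\|_2\le2\nu/\Xi$.

For fixed $x$, the polynomial $y\mapsto(\omega-\omega^+)(tx+\bar ty)$ has $\bar t^{\,i}J_i\omega$ as its component of order $i$. Its $L^2$ norm is thus at least $\bar t^{\,r}\nu$. On the other hand, Lemma \ref{lem:transfer} and \eqref{eq:hyper} give
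\begin{align*}
\E\big[|\omega^+(Z)|^2\big]\le4\cdot3^r\Lambda\,\nu^2/\Xi^2=\eps\Lambda\,\bar t^{\,2r}\nu^2/4 .
\end{align*}
By Markov's inequality, outside an event of probability at most $\eps\Lambda$ we have $\E[|\omega^+(Z)|^2\,|\,X]\le\bar t^{\,2r}\nu^2/4$. The triangle inequality then gives $\E[\Delta(Z)\,|\,X]\ge\bar t^{\,2r}\nu^2/4$. Applying \eqref{eq:CW} conditionally on $X$, we obtain
\begin{align*}
\P\big(\Delta(Z)\le a_0\big)\le2\eps\Lambda,\qquad a_0:=\Big(\frac{\eps}{2C_0r}\Big)^{2r}\frac{\bar t^{\,2r}\,\kappa}{4(r+1)\Xi^{2r}}.
\end{align*}
Put $a:=\eps a_0\le1$ and $\psi:=\Delta/(\Delta+a)$. Then $\E[1-\psi(Z)]\le3\eps\Lambda$.

\smallskip\noindent\underline{Step 2}: integration by parts. The vector fields $\xi_i:=\sum_j\operatorname{adj}(\Gamma)_{ij}\nabla p_j$ satisfy $\xi_i\cdot\nabla p_j=\Delta\mathbf 1_{i=j}$. For $g$ smooth and bounded with bounded gradient, we thus have $(\partial_ig)(p)\,\psi=\xi_i\cdot\nabla(g\circ p)/(\Delta+a)$. Integrating by parts in $Y$,
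\begin{align*}
\E\big[(\partial_ig)(p(Z))\,\psi(Z)\big]=\E\Big[g(p(Z))\Big(\frac{\delta_y[\xi_i(Z)]}{\bar t\,(\Delta(Z)+a)}+\frac{(\xi_i\cdot\nabla\Delta)(Z)}{(\Delta(Z)+a)^2}\Big)\Big].
\end{align*}
The two numerators are polynomials in $(X,Y)$ of degree at most $4r$. With $G:=\max_j|\nabla p_j|$, Hadamard's inequality gives $\Delta\le G^{2m}$ and $|\xi_i|\le mG^{2m-1}$. By \eqref{eq:hyper}, $\|G\|_{4m}\le m\sqrt d\,(4m)^{d/2}$. Hence $\|\Delta\|_2$ and $\|\xi_i\|_2$ are at most $(2r)^{Cr}$. By \eqref{eq:div} and \eqref{eq:hyper}, so are the Gaussian $L^4$ norms of the numerators, for a larger $C$.

Let $\pi$ be the image of the measure $\psi\mu_t$ under $p$. Lemma \ref{lem:transfer} now shows that
\begin{align*}
\Big|\int\partial_ig\,\dint\pi\Big|\le\Lambda\Theta\,\|g\|_\infty,\qquad\Theta:=\frac{(2r)^{Cr}}{\bar t\,a^2}.
\end{align*}
Consequently, translating $\pi$ by a vector $c$ changes it by a measure of total mass at most $\Lambda\Theta\sum_i|c_i|$. With $\eta:=\eps/(m\Theta)$, we get $|\int(f-f_\eta)\,\dint\pi|\le\eps\Lambda$. Adding the bound on $\E[1-\psi(Z)]$ gives $4\eps\Lambda$. The estimate on $\log(1/\eta)$ follows from the definitions of $\Xi$, $a$ and $\Theta$.
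\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stats}]
Let $f:=\mathbf 1_B$ and $\eps':=\eps^2/100$. Let $\eta$ be given by Lemma \ref{lem:smoothing} with $\eps'$ in place of $\eps$. Then
\begin{align*}
\log(1/\eta)\le Cd^2\log(2/\bar t\,)\,m_\eps^2+C\log(1/\kappa).
\end{align*}
The assumption on $D$ therefore allows us to apply Lemma \ref{lem:smoothing} and Proposition \ref{prop:EE} with $\eps'$. Put $a:=\int f_\eta(p)\,\dint\gamma$. These two results and \eqref{eq:CS} give
\begin{align*}
|\mu_t(S)-a|\le\Adv\,\sqrt{a(1-a)}+5\eps'\Lambda .
\end{align*}
Applied to $\mu=\gamma$, the lemma also gives $|a-\gamma(S)|\le4\eps'$. Hence
\begin{align*}
|\mu_t(S)-\gamma(S)|\le\Adv\,\sqrt{\gamma(S)(1-\gamma(S))}+\big(2\sqrt{\eps'}+9\eps'\big)\Lambda ,
\end{align*}
and $2\sqrt{\eps'}+9\eps'\le\eps$.
\end{proof}

\subsection{Examples and counterexamples}

In a model of the form ``signal plus Gaussian noise'', passing from $\mu$ to $\mu_t$ only multiplies the signal by $t$. Our theorems then give lower bounds for the model itself.

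\begin{example}[Tensor PCA]
Fix $a\ge3$ and let $n=N^a$. One observes $\beta\,u^{\otimes a}+Y$, with $u$ uniform on $\{\pm1\}^N$. This observation has law $\mu_t$, where $\mu$ is the same model with signal $\beta/t$. Let $u'$ be an independent copy of $u$. The usual computation \cite{KWB} and Khintchine's inequality give
\begin{align*}
\Adv^2=\sum_{j=1}^D\frac{(\beta/t)^{2j}}{j!}\,\E\big[(u\cdot u')^{aj}\big]\le\sum_{j=1}^D\big(e\,t^{-2}\beta^2(aN)^{a/2}D^{a/2-1}\big)^j .
\end{align*}
Let $\beta=N^{-a/4-\alpha}$ with $\alpha>0$, and let $0<b<b'<2\alpha/(a-2)$. Take $t=1/(1000d)$ and $D=\lfloor N^{2b'}\rfloor$. If $d$ is polylogarithmic in $N$, then $\Adv\to0$. By Theorem \ref{thm:trees}, trees of polylogarithmic degree and depth $N^b$ have vanishing advantage.
\end{example}

\begin{example}[A sharp threshold]
Consider the $N\times N$ spiked Wigner model, with a spike whose entries are independent copies of a fixed centered subgaussian variable of variance one. Below the spectral threshold, $\Lambda$ is bounded whenever $D=o(N/\log N)$ \cite[Section 3.2]{KWB}. Since Corollary \ref{cor:trees} allows $t$ arbitrarily close to one, it applies to every fixed signal strength below that threshold. There, no tree of bounded degree and depth $o(\sqrt{N/\log N})$ detects the spike with vanishing error.
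\end{example}

The last two examples are in the spirit of \cite{HW}. They show what cannot be improved.

\begin{example}[Noise is necessary]
Let $n=1$ and let $\mu$ be the Gauss--Hermite quadrature measure with $D$ atoms. Then $\Adv=0$. Binary search decides whether the input is an atom with $O(\log D)$ linear queries. So at $t=1$, a tree of depth $O(\log D)$ separates $\mu$ from $\gamma$ without error.
\end{example}

\begin{example}[Linear depth is too much]\label{ex:code}
Fix $t\in(0,1)$. By the Gilbert--Varshamov bound, there is a linear code $\mathcal C\subset\{\pm1\}^n$ with dual distance greater than $D$ and $|\mathcal C|\le2\sum_{i\le D}\binom ni$. Let $X_i:=c_i|W_i|$, with $c$ uniform on $\mathcal C$ and independent of $W$. The $X_i$ are $D$-wise independent standard Gaussian variables, so $\Adv=0$.

Under $\mu_t$, the signs of the coordinates differ from those of $c$ independently, each with probability $\rho:=\arccos(t)/\pi<\frac12$. Fix $\rho'\in(\rho,\frac12)$, and accept when the sign vector is within Hamming distance $\rho'n$ of $\mathcal C$. As $n\to\infty$, this test accepts with probability tending to one under $\mu_t$. Under $\gamma$, it accepts with probability at most $|\mathcal C|\,e^{-2(1/2-\rho')^2n}$. This tends to zero if $n=C_tD$, for a large enough integer $C_t$ depending only on $t$. The test is a tree of degree one and depth $C_tD$.
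\end{example}

\begin{thebibliography}{99}

\bibitem{Aro} N. Aronszajn, \emph{Theory of reproducing kernels}, Trans. Amer. Math. Soc. 68 (1950).

\bibitem{Arv} W. Arveson, \emph{The curvature invariant of a Hilbert module over $\mathbb C[z_1,\dots,z_d]$}, J. Reine Angew. Math. 522 (2000).

\bibitem{BKZ} V. I. Bogachev, E. D. Kosov and G. I. Zelenov, \emph{Fractional smoothness of distributions of polynomials and a fractional analog of the Hardy--Landau--Littlewood inequality}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{BHJK} R.-D. Buhai, J.-T. Hsieh, A. Jain and P. K. Kothari, \emph{The quasi-polynomial low-degree conjecture is false}, FOCS 2025.

\bibitem{CW} A. Carbery and J. Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. 8 (2001).

\bibitem{DKLP} I. Diakonikolas, D. M. Kane, S. Liu and T. Pittas, \emph{PTF testing lower bounds for non-Gaussian component analysis}, FOCS 2025.

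\bibitem{HW} J. Holmgren and A. S. Wein, \emph{Counterexamples to the low-degree conjecture}, ITCS 2021.

\bibitem{Hop} S. B. Hopkins, \emph{Statistical inference and the sum of squares method}, PhD thesis, Cornell University, 2018.

\bibitem{HKKLMT} J.-T. Hsieh, D. M. Kane, P. K. Kothari, J. Li, S. Mohanty and S. Tiegel, \emph{Rigorous implications of the low-degree heuristic}, arXiv:2601.05850.

\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{Kan11} D. M. Kane, \emph{$k$-independent Gaussians fool polynomial threshold functions}, CCC 2011.

\bibitem{Kan14} D. M. Kane, \emph{A pseudorandom generator for polynomial threshold functions of Gaussian with subpolynomial seed length}, arXiv:1210.1280.

\bibitem{Kan15} D. M. Kane, \emph{A polylogarithmic PRG for degree $2$ threshold functions in the Gaussian setting}, arXiv:1404.1103.

\bibitem{KM} Z. Kelley and R. Meka, \emph{Random restrictions and PRGs for PTFs in Gaussian space}, arXiv:2103.14134.

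\bibitem{KWB} D. Kunisky, A. S. Wein and A. S. Bandeira, \emph{Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio}, arXiv:1907.11636.

\bibitem{Man} P. Mansanarez, \emph{Edgeworth expansion on sums of Wiener chaos}, arXiv:2611.19528.

\bibitem{MPS} P. Mansanarez, G. Poly and Y. Swan, \emph{Edgeworth expansion on Wiener chaos}, preprint, 2025.

\bibitem{NNP} I. Nourdin, D. Nualart and G. Poly, \emph{Absolute continuity and convergence of densities for random vectors on Wiener chaos}, Electron. J. Probab. 18 (2013).

\bibitem{SY} J. M. Steele and A. C. Yao, \emph{Lower bounds for algebraic decision trees}, J. Algorithms 3 (1982).

\bibitem{Wan} M. Wan et al., \emph{Untruncated mollification and explicit PTF lower bounds for non-Gaussian component analysis}, arXiv:2612.01527.

\bibitem{YZ} P. Yao and M. Zhao, \emph{A pseudorandom generator for functions of low-degree polynomial threshold functions}, arXiv:2504.10904.

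\end{thebibliography}

\end{document}
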